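\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\Sp}{\mathbb S}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathcal P}\newcommand{\YY}{\mathcal Y}\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}\newcommand{\VV}{\mathcal V}\newcommand{\CC}{\mathcal C}
\newcommand{\sN}{\mathsf N}\newcommand{\pa}{\partial}
\newcommand{\THH}{\mathrm{THH}}\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Cok}{\mathrm{Cok}\,J}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\Nm}{Nm}

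\title{Cotangent bundles distinguish exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge5$. We prove that every closed exact Lagrangian in the cotangent bundle of a homotopy $n$-sphere is diffeomorphic to the base. Two homotopy $n$-spheres therefore have symplectomorphic cotangent bundles if and only if they are diffeomorphic. This includes the Milnor and Kervaire spheres, which bound parallelizable manifolds. The proof combines the generating functions of \cite{ACGK} with a duality argument for their difference functions and two new results on the algebraic $K$-theory of the sphere spectrum. As an application, a re-parameterization of the zero-section of $T^*S^n$ is Hamiltonian isotopic to the standard one only if it is smoothly isotopic to the identity of $S^n$.
\end{abstract}

\maketitle

\section{Introduction}

Arnold's nearby Lagrangian conjecture predicts that a closed exact Lagrangian $L\subset T^*M$ can be moved to the zero-section by a Hamiltonian isotopy. The projection $L\to M$ is always a homotopy equivalence \cite{Ab2,Kr}. A counterexample to the conjecture has recently been announced \cite{OA}, with $M$ a product of two spheres and $L$ diffeomorphic to $M$. That leaves open whether $T^*M$ determines the smooth structure of $M$. We answer this question for homotopy spheres.

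Write $\Theta_n$ for the group of oriented homotopy $n$-spheres, and $bP_{n+1}$ for the subgroup of boundaries of parallelizable manifolds \cite{KM}.

\begin{Theorem}\label{t:main}
Let $M$ be an oriented homotopy sphere of dimension $n\ge5$. Let $L\subset T^*M$ be a closed exact Lagrangian, oriented so that its projection has degree one. Then $[L]=[M]$ in $\Theta_n$.
\end{Theorem}

A symplectomorphism of cotangent bundles carries one zero-section to a simply connected, hence exact, Lagrangian in the other. This gives the following.

\begin{Corollary}
Two homotopy spheres of dimension at least five have symplectomorphic cotangent bundles if and only if they are diffeomorphic.
\end{Corollary}

For example, the homotopy $7$-spheres give fifteen pairwise non-symplectomorphic structures on $S^7\times\R^7$. Our methods say nothing about dimension four, or about the Hamiltonian isotopy class of $L$.

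Earlier results concern the quotient $\Theta_n/bP_{n+1}$. Abouzaid \cite{Ab} proved that $[L]$ vanishes there when $M=S^{4k+1}$, and Ekholm, Kragh and Smith \cite{EKS} proved that $[L]=\pm[M]$ there for all odd $n$. In arbitrary dimension, Porcelli--Smith \cite{PS,PS2} and Abouzaid--\'Alvarez-Gavela--Courte--Kragh \cite{AACK,AG} showed that $[L]-[M]$ is represented in the cokernel of $J$ by a multiple of the Hopf class $\eta$. This leaves even dimensions undecided, beginning with $n=10$. None of these results constrains the $bP_{n+1}$ part, a problem raised in \cite[Introduction]{AACK}.

The proof starts, as in \cite{AACK,AG}, from a generating function on a bundle of tubes \cite{ACGK}. We extend it over a cobordism, so that its fiberwise critical locus is a framed cobordism $W$ from $L$ to $M$, up to extra copies of $M$. Because $L$ is embedded, the difference function identifies the surgery obstruction of $W$ with an invariant of a class in $K_{n+1}$ of the $2$-local sphere spectrum. For the signature, Borel's theorem makes this invariant vanish. The existence of the extension, and the vanishing of the Kervaire invariant, rest on the next two theorems. Here $\Sp$ is the sphere spectrum and $G=GL_1\Sp$. The trace $K(\Sp)\to\THH(\Sp)=\Sp$ is left inverse to the unit, and similarly for $\Sp_{(2)}$.

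\begin{Theorem}\label{t:units}
Let $n\ge5$ and $x\in\pi_nBG$. If the image of $x$ in $K_n(\Sp)$ comes from the unit $\pi_n\Sp\to K_n(\Sp)$, then the $2$-primary component of $x$ lies in the image of $J\colon\pi_nBO\to\pi_nBG$.
\end{Theorem}

\begin{Theorem}\label{t:K}
Let $m\ge3$ be odd, and let $R$ be an $E_1$-ring whose only non-zero homotopy groups are $\pi_0R\cong\pi_{m-1}R\cong\F_2$. Then $K_{2m}(\Sp_{(2)})\to K_{2m}(R)$ vanishes on the kernel of the trace.
\end{Theorem}

Several of the tools have precedents. Difference functions were applied to nearby Lagrangians in \cite{CP}. Lemma \ref{l:witt} is a relative and quadratic form of the duality for Legendrians in \cite{EES}, and the forms it compares are modelled on those of Browder and Livesay \cite{BL}. Weiss \cite{We} used the symmetry $f\mapsto-f$ of spaces of functions to detect elements of $bP_{4k}$. The logarithm in Section \ref{s:units} is analogous to those of Oliver and Taylor \cite{Ol} and Rezk \cite{Re}. The relevance of the Hatcher--Waldhausen map to generating functions is due to Kragh \cite{Kr2}.

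Finally, Theorem \ref{t:main} removes the restrictions on the dimension and on the diffeomorphism from the re-parameterization theorem of \cite{EKS,DE}.

\begin{Theorem}\label{t:param}
Let $n\ge5$, let $z\colon S^n\to T^*S^n$ be the zero-section, and let $\phi$ be a diffeomorphism of $S^n$. The maps $z$ and $z\circ\phi$ are Hamiltonian isotopic if and only if $\phi$ is smoothly isotopic to the identity.
\end{Theorem}

\section{Bounding manifolds from generating functions}

In this section we deduce Theorem \ref{t:main} from Theorems \ref{t:units} and \ref{t:K}. Framings are stable framings, and $H$ denotes the Eilenberg--MacLane spectrum of $\F_2$.

\subsection{Tubes and partitions}
A \emph{partition} is a codimension zero submanifold of $\R^N$ that equals a fixed half-space outside a compact set. Let $\PP_r$ be Waldhausen's space of partitions obtained, up to isotopy, by attaching $r$ trivial handles of index $d$ to the half-space, in the limit $d,N-d\to\infty$. Its points for $r=1$ are called \emph{tubes}. Attaching another handle off to one side defines $\PP=\operatorname{colim}\PP_r$. A partition modulo a low half-space is a wedge of $d$-spheres, which gives maps $\PP_r\to BGL_r(\Sp)$. We use the following facts.
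\begin{enumerate}
\item[(W1)] There is an equivalence $\PP^+\simeq Q_0S^0$ under which $\PP^+\to BGL(\Sp)^+$ is the unit \cite{Wa,WJR}.
\item[(W2)] The map $J\colon BO\to BG$ lifts to $\PP_1$ \cite{Wa}.
\item[(W3)] For $n\ge3$, the composite $\pi_{n-1}\Sp=\pi_nBG\to K_n(\Sp)\to\pi_n\Sp$ is multiplication by $\eta$ \cite{BW,Sch}.
\end{enumerate}

Consider a bundle of partitions over a compact manifold $B$. Discard a low half-space and compactify the horizontal $\R^{N-1}$ to a sphere. The result is a bundle of compact cobordisms
\[
Y\subset B\times S^{N-1}\times\R\subset B\times\R^N
\]
from $\pa_-Y$ to $\pa_+Y$. Let $P$ be the local system of spectra with fibers $\Sigma^\infty(Y_b/\pa_-Y_b)$. A \emph{height function} is a function $F\colon Y\to\R$ that has $\pa_-Y$ and $\pa_+Y$ as its minimal and maximal level sets, both fiberwise regular. Height functions form a convex set, so they extend from $\pa B$ to $B$. The symplectic input is the following.
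\begin{enumerate}
\item[(G)] The Lagrangian $L$ of Theorem \ref{t:main} is generated by a height function on a bundle of tubes over $M$ \cite[Theorem E]{ACGK}; see \cite[Section 2]{AG} for this formulation. Adding a fiberwise non-degenerate quadratic form in new variables, cut off at infinity, gives another such function. This changes the associated class in $\pi_nBG$ by $J$ of the negative eigenbundle, and constant forms realize the stabilizations of tubes \cite[Sections 3--4]{ACGK}.
\end{enumerate}

\subsection{A framed cobordism}

\begin{Lemma}\label{l:fill}
There are a compact framed $(n+1)$-manifold $B$ with $\pa B=M\sqcup-M$, a map $B\to\PP_r$, and a height function $F$ on the associated bundle $Y$, with the following properties.
\begin{enumerate}
\item Over each component of $\pa B$, regular levels of $F$ cut $Y$ into $r$ bundles of cobordisms $Y_1,\dots,Y_r$, whose fibers have one handle each. Over the first component, $F|_{Y_1}$ generates $L$. The other $2r-1$ pieces generate the zero-section.
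\item The local system $P_{(2)}$ extends to a closed framed manifold $\hat B=B\cup M\times[0,1]$. The class of $(\hat B,\Sigma^{-d}P_{(2)})$ in $\Omega^{\mathrm{fr}}_{n+1}(BGL(\Sp_{(2)})^+)$ is represented by an element $\alpha\in K_{n+1}(\Sp_{(2)})$ of trace zero.
\end{enumerate}
The integer $r$ can be increased without changing $\alpha$.
\end{Lemma}

\begin{proof}
Let $\tau\in\pi_n\PP_1$ classify the bundle in (G), with image $x\in\pi_nBG$. By (W1), Theorem \ref{t:units} applies to $x$. After adding a quadratic form we may therefore assume that $x$ has odd order. Then $\eta x=0$. Since the trace is left inverse to the unit, (W1) and (W3) show that $\tau$ vanishes in $\pi_n\PP^+$.

Choose a based null-homotopy $\nu\colon M\times[0,1]\to\PP^+$ of $\tau$, and a based null-homotopy of $x$ in $BGL_1(\Sp_{(2)})$. Together they give a map $M\times S^1\to BGL(\Sp_{(2)})^+$ that factors through the collapse to $S^{n+1}$, and so define $\alpha$. Changing $\nu$ by $y\in\pi_{n+1}\PP^+=\pi_{n+1}\Sp$ changes the trace of $\alpha$ by $y$. We can thus make this trace zero. Frame $M\times S^1$ as the boundary of $M\times D^2$, so that it represents the bordism class of $\alpha$.

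The map $\PP\to\PP^+$ is an isomorphism in framed bordism. Hence $\nu$ is framed bordant, relative to its boundary, to a map $B\to\PP$. This gives (2). By compactness the map lands in some $\PP_r$. Over $\pa B$ it is given by $\tau$ and by a constant tube, each with $r-1$ trivial handles attached. Stack these handles on top, give each constant piece a function with one non-degenerate critical point at a constant level, and extend over $B$. This gives (1). To increase $r$, stack one more handle over all of $B$.
\end{proof}

Take all data to be products near $\pa B$. After a generic perturbation of $F$ elsewhere, its fiberwise gradient $\nabla F$ is transverse to zero, and the zero set $W$ embeds in $J^1B$. The manifold $W$ is compact and is framed by $\nabla F$. Every component of $\pa W$ maps to the corresponding component of $\pa B$ with degree $(-1)^d$. Thus, up to an overall sign,
\begin{equation}\label{e:bdry}
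\pa W=L\sqcup(r-1)M\sqcup r(-M).
\end{equation}
It remains to study the surgery obstruction of $W$ when $n+1=2m$, $m\ge3$. We take coefficients in $\Q$ if $m$ is even and in $\F_2$ if $m$ is odd.

\subsection{The difference function}
Let $\YY=Y\times_BY$, with the involution $\iota(v,v')=(v',v)$, and put
\[
\delta(v,v')=F(v)-F(v'),\qquad \EE=(\pa_-Y\times_BY)\cup(Y\times_B\pa_+Y)\subset\{\delta\le0\}.
\]
Since $W$ embeds in $J^1B$, the only critical points of $\delta$ at level zero form the diagonal copy of $W$. Near it,
\[
\delta=\langle v-v',g\rangle,\qquad g=\int_0^1\nabla F\bigl(v'+t(v-v')\bigr)\,dt .
\]
The functions $y_\pm=\frac12(g\pm(v-v'))$ are normal coordinates to $W$. They are exchanged by $\iota$, and $\delta=|y_+|^2-|y_-|^2$. Fix a small invariant neighborhood $\NN=\{|y_\pm|\le\varepsilon\}\cong W\times D^N\times D^N$, and let $\NN_-\subset\NN$ be the face $|y_-|=\varepsilon$. Let $\YY_-$ be the closure of $\{\delta\le0\}\setminus\NN$. Then
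\[
\YY=\YY_-\cup\NN\cup\iota\YY_-
\]
is a decomposition into codimension zero pieces, with $\YY_-\cap\NN=\NN_-$.

Let $(Z,Z_-)$ be one of the pairs $(\YY,\EE)$, $(\YY,\YY_-)$, $(\NN,\NN_-)$, and let $Z^\pa$ be the part of $Z$ over $\pa B$. In each case $\pa Z\subset Z_-\cup\iota Z_-\cup Z^\pa$. Define
\[
\VV(Z,Z_-)=H^{m+N}(Z,Z_-\cup Z^\pa),\qquad\langle a,b\rangle=\int_Za\cup\iota^*b .
\]
As $\iota$ has degree $(-1)^N$, this form is symmetric.

For $m$ odd it has a quadratic refinement. Let $\rho$ be the regular representation of $C_2$, so that $Z\subset B\times N\rho$. The Pontryagin--Thom collapse, followed by $z\mapsto(z,\iota z)$, is an equivariant stable map
\[
S^{2m+N\rho}\longrightarrow\bigl(Z/(Z_-\cup Z^\pa)\bigr)^{\wedge2}.
\]
Composing with $a\wedge a$ gives
\[
q(a)\in\pi_{2m}(\Sigma^mH\otimes\Sigma^mH)^{hC_2}\cong\Z/2 .
\]
To compute this group, recall that the Tate diagonal $X\to(X\otimes X)^{tC_2}$ is $2$-completion for bounded below $X$ \cite[Theorem III.1.7]{NS}. The group therefore agrees with $\pi_{2m}$ of the homotopy orbits, and is generated by the norm of the bottom class. Expanding $(a+b)^{\wedge2}$ gives $q(a+b)=q(a)+q(b)+\langle a,b\rangle$.

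\begin{Lemma}\label{l:W}
Under the Thom isomorphism $\VV(\NN,\NN_-)\cong H^m(W,\pa W)$, the bilinear form is the intersection form up to sign, and $q$ is the Kervaire form of the framing.
\end{Lemma}

\begin{proof}
The first statement is clear from the coordinates. In the same coordinates, the equivariant map above is the framed fundamental class of $W$ followed by its diagonal, smashed with a linear automorphism of $S^{N\rho}$. That automorphism acts trivially on a group of order two. So $q(a)$ is the image of
\[
[W,a]\in\pi^s_{2m}K(\F_2,m)\cong\Z/2
\]
under a homomorphism that does not depend on $W$. This homomorphism is non-zero, by the quadratic identity on $S^m\times S^m$. The function $a\mapsto[W,a]$ is Brown's description of the Kervaire form \cite{Br}.
\end{proof}

The next lemma is where we use again that $L$ is embedded.

\begin{Lemma}\label{l:witt}
The forms on $\VV(\YY,\EE)$ and $\VV(\NN,\NN_-)$ are non-degenerate. They have the same signature if $m$ is even, and the same Arf invariant if $m$ is odd.
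\end{Lemma}

\begin{proof}
We first claim that over $\pa B$ all three pairs have cohomology only in degrees $N$ and $N+n$. For $(\NN,\NN_-)$ this holds because $\pa W$ consists of homotopy spheres. For $(\YY,\EE)$ it holds because the fiberwise quotient is stably a wedge of $N$-spheres, and $M$ is a homotopy sphere.

For $(\YY,\YY_-)$, filter by the blocks $Y_i\times_MY_j$ with $i\ge j$, in order of increasing $i-j$. A block with $i>j$ is attached along
\[
(\pa_-Y_i\times_MY_j)\cup(Y_i\times_M\pa_+Y_j),
\]
and contributes the cohomology of $M$ shifted by $N$. In a block with $i=j$, critical points of $\delta$ off the diagonal would be double points of the Lagrangian generated by $F|_{Y_i}$. There are none. A downward gradient-like flow, which leaves the block only through $\{\delta\le0\}$, then shows that the block contributes only its component of $(\NN,\NN_-)$. This proves the claim.

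Put $e=m+N$. By the claim, each of the three groups $\VV(Z,Z_-)$ equals $H^e(Z,Z_-)$. Non-degeneracy follows from Poincar\'e--Lefschetz duality. Put $\YY'=\YY_-\cup\NN$, and consider the Mayer--Vietoris sequence
\begin{equation}\label{e:MV}
H^e(\YY,\YY_-)\longrightarrow H^e(\YY,\EE)\oplus H^e(\NN,\NN_-)\longrightarrow H^e(\YY',\EE).
\end{equation}
Both components of the first map preserve the bilinear and quadratic forms. Indeed, for the pair $(\YY,\YY_-)$ the map $z\mapsto(z,\iota z)$ sends the complement of $\NN$ to the base point.

Duality on $\YY'$, followed by $\iota^*$, identifies the last group in \eqref{e:MV} with the dual of the first. Give the middle group the difference of the two forms. The second map is then the adjoint of the first. By exactness, the image of the first map is its own orthogonal complement. The difference of the quadratic forms vanishes on this image, and the lemma follows.
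\end{proof}

\subsection{The signature}
By Atiyah duality, $Y_b/\pa_+Y_b$ is $N$-dual to $Y_b/\pa_-Y_b$. The coevaluation is the Pontryagin--Thom collapse followed by the diagonal. Thus $\YY/\EE$ is fiberwise $\Sigma^NP\otimes P^\vee$. If $U$ is the local system formed by the homology of the fibers of $P$, then
\begin{equation}\label{e:End}
\VV(\YY,\EE)\cong H^m(B,\pa B;\End U)\cong H^m(\hat B;\End U).
\end{equation}
The map $(v,v')\mapsto((v,v'),(v',v))$ is the square $(v,v')\mapsto((v,v),(v',v'))$ of the coevaluation, followed by the exchange of the two dual factors. It follows that the bilinear form is $\pm\int\Tr(ab)$. For $m$ odd, regard a class as a map $a\colon P\to\Sigma^mH\otimes P$. Then also
\begin{equation}\label{e:q}
q(a)=\int_B\Tr(s\circ a^{\otimes2}),
\end{equation}
where $s$ is the exchange of factors on $P\otimes P$, and the trace is taken in spectra with $C_2$-action.

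If $(\hat B,U)$ bounds a framed manifold with a local system, the classes that extend over that manifold form a Lagrangian subspace of \eqref{e:End}, by duality.

\begin{Lemma}\label{l:sign}
If $m$ is even and $r$ is large enough, then $W$ has signature zero.
\end{Lemma}

\begin{proof}
The group $K_{2m}(\Q)$ is torsion \cite{Bo}. Since the plus construction preserves framed bordism, Lemma \ref{l:fill}(2) shows that a non-zero multiple of $(\hat B,U)$ bounds over $BGL_r(\Q)$ once $r$ is large. So the form \eqref{e:End} has signature zero. Now apply Lemmas \ref{l:W} and \ref{l:witt}.
\end{proof}

\subsection{The Kervaire invariant}
Let $m$ be odd. The form \eqref{e:q} depends on more than the mod $2$ homology of $P$. We construct a ring $R$, as in Theorem \ref{t:K}, that retains enough information.

For a perfect $H$-module $U$, let $\sN U=U\otimes_HU$ with its $C_2$-action. The exchange $s$ is an equivariant automorphism of $\sN U$. Make $H^{tC_2}$ an $H$-algebra by the Tate-valued Frobenius $\varphi\colon H\to H^{tC_2}$. The Tate diagonal induces a natural symmetric monoidal map
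\[
U\otimes_HH^{tC_2}\longrightarrow(\sN U)^{tC_2}
\]
\cite[Sections III.3, IV.1]{NS}. It is an equivalence, since both sides are exact in $U$ and agree for $U=H$. Let $p\colon H^{tC_2}\to\Sigma^{m+1}H$ be the $H$-linear map that is an isomorphism on $\pi_{m+1}$. Fix an $H$-linear null-homotopy of $p\varphi$. Define a natural transformation
\[
\gamma_U\colon U\longrightarrow U\otimes_HH^{tC_2}\xrightarrow{\ s\ }U\otimes_HH^{tC_2}\xrightarrow{1\otimes p}\Sigma^{m+1}U .
\]

Let $\CC$ be the stable $\infty$-category of pairs $(U,h)$, where $h$ is a null-homotopy of $\gamma_U$. A morphism is a map $f\colon U\to U'$ together with a homotopy between the two resulting null-homotopies of $\gamma_{U'}f$. Hence there are fiber sequences
\begin{equation}\label{e:maps}
\Sigma^{m-1}\map_H(U,U')\to\map_\CC((U,h),(U',h'))\to\map_H(U,U').
\end{equation}

For a finite spectrum $P$, the exchange induces a natural automorphism $s_P$ of $(P\otimes P)^{tC_2}\simeq P^\wedge_2$. By base change, $\gamma_{H\otimes P}=p\varphi\otimes s_P$. The fixed null-homotopy of $p\varphi$ therefore lifts $P\mapsto H\otimes P$ to an exact functor into $\CC$. Let $R$ be the endomorphism ring of the image of $\Sp$. By \eqref{e:maps}, $R$ satisfies the hypothesis of Theorem \ref{t:K}. Perfect $R$-modules form a full subcategory of $\CC$, and our functor is base change along $\Sp\to R$.

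\begin{Lemma}\label{l:arf}
If $m$ is odd and $r$ is large enough, then $W$ has Kervaire invariant zero.
\end{Lemma}

\begin{proof}
Let $Q$ be the fiber of
\[
(\sN\Sigma^mH)^{hC_2}\longrightarrow(\sN\Sigma^mH)^{tC_2}=\Sigma^mH^{tC_2}\xrightarrow{\ p\ }\Sigma^{2m+1}H .
\]
Take a local system $(U,h)$ of objects of $\CC$ on any space, and a map $a\colon U\to\Sigma^mU$ of local systems of $H$-modules. The trace $\Tr(s\circ\sN a)$ is a map from that space to $\Omega^\infty(\sN\Sigma^mH)^{hC_2}$. Symmetric monoidal functors preserve traces, so its image in $\Sigma^{2m+1}H$ is $\Tr(\gamma_U\circ a)$. Thus $h$ lifts it to a class $\theta(a)$ in $Q$-cohomology, natural under pullback.

Next we compare $\theta$ with $q$. The multiplication map
\[
(\Sigma^mH\otimes\Sigma^mH)^{hC_2}\to(\sN\Sigma^mH)^{hC_2}
\]
induces $\Sigma^m\varphi$ on Tate constructions, so the null-homotopy of $p\varphi$ lifts it to $Q$. This lift is injective on $\pi_{2m}$. Indeed, multiplication is an isomorphism on $\pi_{2m}$ of the homotopy orbits, and in the fiber sequence
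\[
(\sN\Sigma^mH)_{hC_2}\to Q\to\Sigma^m\fib(p)
\]
the last term has $\pi_{2m+1}=0$. When $(U,h)$ comes from a local system of finite spectra, $h$ is defined by the same null-homotopy of $p\varphi$. The lift therefore carries $\Tr(s\circ a^{\otimes2})$ to $\theta(a)$. By \eqref{e:q}, for a class $a$ in \eqref{e:End},
\begin{equation}\label{e:theta}
q(a)=0\quad\Longleftrightarrow\quad\int_{\hat B}\theta(a)=0\in\pi_{2m}Q .
\end{equation}
Here $a$ is supported in $B$, and $\theta$ is formed using $R\otimes P_{(2)}$.

By Theorem \ref{t:K}, the class $\alpha$ maps to zero in $K_{2m}(R)$. For large $r$, the pair $(\hat B,R\otimes P_{(2)})$ consequently bounds a framed manifold with a local system of shifted free $R$-modules. If $a$ extends over this manifold then so does $\theta(a)$, and $q(a)=0$ by \eqref{e:theta}. So $q$ vanishes on a Lagrangian subspace of \eqref{e:End}, and its Arf invariant is zero. Lemmas \ref{l:W} and \ref{l:witt} finish the proof.
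\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Make $W$ connected by taking connected sums, and remove neighborhoods of arcs joining its boundary components. By \eqref{e:bdry}, the result is a framed manifold whose boundary represents $\pm([L]-[M])$. If $n$ is even, then $bP_{n+1}=0$ \cite{KM} and we are done. If $n$ is odd, these operations do not change the middle-dimensional forms. By Lemma \ref{l:sign} or Lemma \ref{l:arf} the surgery obstruction vanishes, so the boundary is the standard sphere \cite{KM}.
\end{proof}

\section{Units of the sphere spectrum}\label{s:units}

In this section we prove Theorem \ref{t:units}. All spaces and spectra are completed at $2$. We use the cyclotomic trace to construct a logarithm on $G$, and show that it is an equivalence on the cokernel of $J$.

\subsection{A logarithm}
Let $\T$ be the circle group and $\psi$ the self-map of $B\T$ induced by squaring. The following description of $\TC(\Sp)$ is from \cite{BHM} and \cite[Section IV.3]{NS}. There are maps
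\[
\ell\colon\TC(\Sp)\to\Sigma B\T_+,\qquad\tau\colon\TC(\Sp)\to\Sp^{B\T},
\]
where $\tau$ is the canonical map to $\THH(\Sp)^{h\T}$, such that
\begin{equation}\label{e:TC}
\Nm\circ\,\ell=(1-\psi^*)\circ\tau .
\end{equation}
Here $\Nm\colon\Sigma B\T_+\to\Sp^{B\T}$ is the norm. Moreover, $\ell$ and the map to $\THH(\Sp)=\Sp$ exhibit $\TC(\Sp)$ as the pullback of the transfer $\Sigma B\T_+\to\Sp$ and the zero map $\Sp\to\Sp$.

Compose with $BG\to K(\Sp)\to\TC(\Sp)$, take loops, and project $B\T_+\to S^0$. We obtain a loop map
\[
\ell_0\colon G\longrightarrow QS^0 .
\]
For connectivity reasons $\ell$ is null on the unit $\Sp\to\TC(\Sp)$. Hence $\ell_0$ annihilates every class $x$ that satisfies the hypothesis of Theorem \ref{t:units}.

The trace $K_1(\Sp^\wedge_2)=\Z_2^\times\to\TC_1(\Sp)$ is an isomorphism \cite{DGM,HM}. On $\pi_1$, the image of $\ell$ is the kernel $2\Z_2$ of the transfer $\Z_2\to\pi_1\Sp$. Since $\log\Z_2^\times=4\Z_2$, there is a unit $\epsilon\in\Z_2^\times$ with
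\begin{equation}\label{e:log}
\ell(c)=\tfrac12\epsilon\log c\qquad(c\in\Z_2^\times).
\end{equation}

Let $V$ be an elementary abelian $2$-group. By the Segal conjecture \cite{Ca}, $[BV,QS^0]$ is the Burnside ring $\hat A(V)=A(V)\otimes\Z_2$. We write $z^\Lambda\in\Z_2$ for the number of fixed points of a subgroup $\Lambda\le V$ on $z\in\hat A(V)$, and call these numbers the \emph{marks} of $z$. They determine $z$. The map $\ell_0$ induces a natural continuous homomorphism $\hat A(V)^\times\to\hat A(V)$.

\begin{Lemma}\label{l:marks}
Let $V$ have rank $r\ge1$. Suppose $u\in\hat A(V)^\times$ has $u^V=c$, and $u^\Lambda=1$ for all $\Lambda\ne V$. Then $\ell_0(u)^V=\epsilon(1-2^{r-1})\log c$.
\end{Lemma}

\begin{proof}
We evaluate both sides of \eqref{e:TC} on $u$, in the group $\pi_1\Sp^{B(V\times\T)}$.

First, $\tau(u)$ is the transfer of $u$ along $BV\to B(V\times\T)$ in the cohomology theory $gl_1\Sp$, up to a universal sign which we suppress. To see this, factor through the group ring $\Sp[G]$; compare \cite{Sch}. The trace of $BG\to K(\Sp[G])$ is the inclusion of the constant loops into $LBG\simeq\Omega^\infty(\T_+\wedge gl_1\Sp)$. The further map to $\THH(\Sp)$ is induced by $\T_+\to S^0$. On homotopy fixed points the composite is
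\[
\Sigma gl_1\Sp\simeq(\T_+\wedge gl_1\Sp)^{h\T}\to(gl_1\Sp)^{B\T},
\]
which is the transfer. We refer to transfers in $gl_1\Sp$ as multiplicative. For finite covers they are given on Burnside rings by multiplicative induction.

Second, by \cite{MSZ}, $[BV_+,\Sigma^\infty B\T_+]$ is the free $\Z_2$-module on the pairs $(\Lambda,\phi)$ with $\Lambda\le V$ and $\phi\colon\Lambda\to\T$ a homomorphism. The norm sends $(\Lambda,\phi)$ to the additive transfer of $1$ from the graph of $\phi$. Let $n_\phi$ be the coefficient of $(V,\phi)$ in $\ell(u)$. Then $\ell_0(u)^V=\sum_\phi n_\phi$.

For $\phi\colon V\to\T$, with graph $\Gamma_\phi\le V\times C_2$, define
\[
m_\phi\colon\pi_1\Sp^{B(V\times\T)}\to\pi_1\Sp^{B\T}
\]
as follows. Pull back along $(v,w)\mapsto(v,\phi(v)w)$, and then apply the $E_\infty$-map $\Sp^{BV}\to\Sp$ given by geometric fixed points. An $E_\infty$-map commutes with transfers of both kinds. So if a class is the transfer from $V\times C_2$ of $y\in\hat A(V\times C_2)$, then $m_\phi$ of that class is the transfer from $C_2$, of the same kind, of the $\Gamma_\phi$-fixed points of $y$.

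Apply this to additive transfers. All the graphs above lie in $V\times C_2$, and none except $\Gamma_\phi$ contains $\Gamma_\phi$. Hence $m_\phi\Nm\ell(u)=n_\phi t$, where $t$ is the transfer of $1$ from the trivial group to $\T$. The element $t$ generates a free $\Z_2$-module. Indeed, its restriction to $C_{2^j}$ lies in the summand $\pi_1^s(BC_{2^j+})$, and has Hurewicz image a generator of $H_1(BC_{2^j};\Z)$.

Now consider multiplicative transfers. Write $[b,c]$ for the multiplicative transfer to $\T$ of the unit in $\hat A(C_2)$ with marks $b$ at the trivial group and $c$ at $C_2$. Transitivity of transfers gives $\tau(c)=[c^2,c]$, and base change along $\psi$ gives $\psi^*\tau(c)=[c,c]$. By \eqref{e:TC} for the trivial group, $\ell(c)t=[c,1]$.

The unit of $\hat A(V\times C_2)$ multiplicatively induced from $u$ has mark $c$ at $V\times C_2$ and mark $c^2$ at $V$. At $\Gamma_\phi$, for $\phi\ne1$, its mark is $u^{\ker\phi}=1$. Therefore
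\[
m_1\tau(u)=[c^2,c],\qquad m_\phi\tau(u)=[1,c]\quad(\phi\ne1).
\]
Since $\phi^2=1$, we also have $m_\phi\psi^*\tau(u)=\psi^*m_1\tau(u)=[c,c]$ for every $\phi$. So \eqref{e:TC} gives $n_1=\ell(c)$, and $n_\phi=-\ell(c)$ for $\phi\ne1$. The sum is $(2-2^r)\ell(c)$, and \eqref{e:log} gives the result.
\end{proof}

\subsection{The cokernel of $J$}
Let $SG$ be the identity component of $G$, identified with $Q_0S^0$ by translation. We recall three classical facts.
\begin{enumerate}
\item[(J1)] Let $J_\otimes$ be the fiber of $\psi^3/1\colon BO_\otimes\to B\mathrm{Spin}_\otimes$. The unit map $SG\to BO_\otimes$ lifts to an $H$-map $SG\to J_\otimes$, with simply connected fiber $\Cok$. The maps from $\Cok$ to $SG$ and to $G/O$ are inclusions of direct factors \cite[Chapters V, VIII]{Ma}. The space $\Cok$ is $K$-acyclic, so every map $\Cok\to J_\otimes$ is null-homotopic \cite{HS}.
\item[(J2)] In degrees at least $3$, $\pi_*SG$ is the sum of $\pi_*\Cok$, the image of $J$, and the groups of order two generated by Adams' elements $\mu_{8k+1}$ and $\eta\mu_{8k+1}$ \cite{Ad,Ma}.
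\item[(J3)] The unit $\pi_*\Sp\to K_*(\Z)$ annihilates $\pi_*\Cok$ \cite{Mi}. It does not annihilate $\eta\mu_{8k+1}$, which is detected in $ko$, or $\eta^2\mu_{8k+1}$, which is a non-zero element of the image of $J$ in degree $8k+3$ \cite{Ad,Q3}.
\end{enumerate}

\begin{Lemma}\label{l:cok}
The restriction of $\ell_0$ to $\Cok$ is injective on homotopy groups.
\end{Lemma}

\begin{proof}
By (J1), the restriction of $1+\ell_0$ lifts to a self-map $f$ of $\Cok$. We show that $f$ is an equivalence.

The mod $2$ cohomology of the symmetric groups is detected on elementary abelian subgroups \cite{Q1}. So the cohomology of $Q_0S^0$, and of its retract $\Cok$, is detected by maps from the spaces $BV$. It is therefore enough to prove that $f$ is surjective on $[BV,\Cok]$ for every $V$. For then $f^*$ is injective, hence bijective since the cohomology has finite type.

Write $[BV,\Cok]=1+\mathfrak c\subset\hat A(V)^\times$. Let $\mathfrak n\subset\hat A(V)$ consist of the elements whose marks at cyclic subgroups vanish. This is the kernel of the map to $KO^0(BV)$. The group $[BV,\mathrm{Spin}]$ is finite, so by (J1), $1+\mathfrak c$ has finite index in $1+\mathfrak n$. Thus $\mathfrak c$ is a compact open subset of $\mathfrak n$.

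The group $1+\mathfrak c$ is torsion-free. Indeed, a torsion unit $u\in[BV,SG]$ has marks $\pm1$. For $\Lambda$ of index two, the unit $[V/\Lambda]-1$ comes from $SO$: it is the map $-1$ on the sum of a trivial line and the line with kernel $\Lambda$. Multiplying $u$ by it changes the parity of the coefficient of $[V/\Lambda]$, and of no other orbit of size two. We may thus make all these coefficients even. All marks are then congruent modulo $4$, and so equal $1$. Hence $u$ comes from $SO$ and is trivial in $[BV,G/O]$. If $u\in1+\mathfrak c$, then $u=1$ by (J1).

By naturality, $\ell_0(u)^\Lambda$ is a linear combination of the numbers $\log u^{\Lambda'}$ with $\Lambda'\le\Lambda$. By Lemma \ref{l:marks}, the coefficient of $\log u^\Lambda$ is a $2$-adic unit when $\Lambda$ is not cyclic. Use the marks at non-cyclic subgroups as coordinates on $\mathfrak n\otimes\Q$. The map
\[
\mathfrak c\to\mathfrak c,\qquad z\mapsto\ell_0(1+z),
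\]
is then analytic, and its Jacobian is triangular with units on the diagonal. It is injective, because the kernel of $\ell_0$ on $1+\mathfrak n$ consists of torsion units. It therefore preserves Haar measure. Its image is a closed subset of full measure in the compact open set $\mathfrak c$, and so is all of $\mathfrak c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:units}]
We may assume that $x$ is $2$-primary. By (W1) and (W2), the image of $J$ satisfies the hypothesis. After subtracting an element of that image, (J2) lets us write $x=x'+x''$, where $x'\in\pi_{n-1}\Cok$ and $x''$ is $0$, $\mu_{8k+1}$ or $\eta\mu_{8k+1}$.

By the hypothesis and (W3), the class of $x$ in $K_n(\Sp)$ is the image of $\eta x$ under the unit. Its image in $K_n(\Z)$ is zero, because $BG\to K(\Z)$ factors through $BGL_1(\Z)$. By (J3), $x''=0$. Finally $\ell_0(x')=0$, so $x'=0$ by Lemma \ref{l:cok}.
\end{proof}

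\section{A square-zero extension of $\F_2$}

In this section we prove Theorem \ref{t:K}. Put $m+1=2k$. The theories $\THH$ and $\TC$ are completed at $2$. Recall that $\THH_*(H)=\F_2[\mu]$ with $|\mu|=2$, and that $\TC_*(H)$ is $\Z_2$ in degrees $0$ and $-1$ and vanishes otherwise \cite{HM,NS}. The description of $\TC(\Sp)$ in Section \ref{s:units} shows that the fiber of $\TC(\Sp)\to\Sp$ is the completion of
\[
D=\Sigma\mathbb{CP}^\infty_{-1}=\fib(\Sigma B\T_+\to\Sp).
\]
This spectrum has one cell $e_i$ in each odd dimension $i\ge-1$. The idea is to write a class in $\pi_{2m}D$ as a product, and to use the $\TC(\Sp)$-module structure of $\TC(R)$.

\subsection{The weight filtration}
Filter $R$ by $\Fil^iR=\tau_{\ge i(m-1)}R$. The associated graded ring is $H\otimes(\Sp\oplus S^{m-1})$, a trivial square-zero extension. There is an induced filtration $\Fil^i$ of $\THH(R)$ by $\T$-spectra, and the Frobenius maps $\Fil^i$ to $(\Fil^{2i})^{tC_2}$ \cite[Appendix A]{AMMN}. The cyclic bar construction shows that $\gr^0=\THH(H)$, that
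\[
\gr^1=\THH(H)\otimes(\T_+\wedge S^{m-1}),
\]
and that $\Fil^i$ and $\gr^i$ are $(im-1)$-connective. For $i\ge1$ the Frobenius of $\gr^i$ is zero, so $\TC(\gr^i)=\Sigma(\gr^i)_{h\T}$.

Put $X=\TC(\Fil^1)$, $X_1=\TC(\gr^1)$ and $X_2=\TC(\Fil^2)$. We have fiber sequences of $\TC(\Sp)$-modules
\[
X\to\TC(R)\to\TC(H),\qquad X_2\to X\to X_1 .
\]
The homotopy groups of $X$ are finite $2$-groups. By \cite{DGM}, $X$ is also the fiber of $K(R)\to K(\F_2)$. The groups $K_i(\F_2)$ have odd order for $i>0$ and vanish for even $i>0$ \cite{Q2}. Therefore
\begin{equation}\label{e:KTC}
K_{2m}(R)\cong\pi_{2m}X\cong\TC_{2m}(R).
\end{equation}

\begin{Lemma}\label{l:wt2}
The action map $\pi_{2m}(D\wedge X_2)\to\pi_{2m}X_2$ is zero.
\end{Lemma}

\begin{proof}
Let $E=\tau_{\le2m-1}\gr^2$, with zero Frobenius. It is an Eilenberg--MacLane spectrum, so $\TC(E)=\Sigma E_{h\T}$ has homotopy only in the degrees $2m,2m+2,\dots$. The connectivity estimates show that the module map $X_2\to\TC(E)$ is an isomorphism on $\pi_{2m}$. Since $D$ has only odd-dimensional cells, $\pi_{2m}(D\wedge\TC(E))=0$.
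\end{proof}

\begin{Lemma}\label{l:wt1}
There is an equivalence $X_1\simeq\Sigma^m\THH(H)$ under which the boundary map $\TC(H)\to\Sigma X_1$ factors as
\[
\TC(H)\longrightarrow\THH(H)\xrightarrow{\ \pa\ }\Sigma^{2k}\THH(H).
\]
The map $\pa$ is $H$-linear, and for some $\lambda\in\F_2$ we have $\pa\mu^l=\lambda\binom lk\mu^{l-k}$ for all $l$.
\end{Lemma}

\begin{proof}
Consider the filtered map $\THH(R)\to\THH(R;H)$, where the coefficients $H$ have weight zero. In weight zero it is the identity. In weight one it is induced by the collapse $\T_+\to S^1$, and has target $\Sigma^m\THH(H)$. As $\gr^1$ is an induced $\T$-spectrum, the composite
\[
X_1\simeq(\gr^1)^{h\T}\to\gr^1\to\Sigma^m\THH(H)
\]
is an equivalence. Naturality of boundary maps gives the factorization, where $\pa$ is the boundary from weight zero to weight one in $\THH(R;H)$.

Now $\THH(R;H)=H\otimes_{H\otimes R}H$ is the bar construction of an augmented filtered $H$-algebra. It is thus a filtered coalgebra over $H$, and the first differential of its spectral sequence is a coderivation. The associated graded coalgebra is the tensor product of $\THH(H)$ with the bar construction of $H\oplus\Sigma^{m-1}H$. In particular, its weight one part is a cofree $\F_2[\mu]$-comodule on one class. So $\pa$ is a map of comodules, determined by its value $\lambda$ on $\mu^k$. Since $\mu$ is primitive, $\Delta\mu^l=\sum_i\binom li\mu^{l-i}\otimes\mu^i$, which gives the formula.
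\end{proof}

\subsection{Classes of even degree}
Let $\xi=\xi_1$ be the first generator of the mod $2$ dual Steenrod algebra $A_*$. Recall that $H_*(H\Z;\F_2)\subset A_*$ contains $\xi^2$.

\begin{Lemma}\label{l:ext}
Every element of $\pi_{2m}D$ is the boundary of a class in $\pi_{2m+1}(D\wedge H\Z/\Sp)$ whose mod $2$ Hurewicz image is either zero or
\[
p_{ij}=e_{2^i-1}\otimes\xi^{2^j}+e_{2^j-1}\otimes\xi^{2^i}+e_{-1}\otimes\xi^{2^i+2^j},
\]
where $2\le i<j$ and $2^i+2^j=2m+2$.
\end{Lemma}

\begin{proof}
A lift exists because $H_{2m}(D;\Z)=0$. Its Hurewicz image is a primitive of the comodule $H_*D\otimes(A_*/\F_2)$. The primitives of this comodule, modulo those coming from $H_*D\otimes A_*$, form $\Ext^1_A(H^*D,\F_2)$. We can alter the lift by any element of $H_{2m+1}(D;\Z)$, and so realize any primitive in the same $\Ext$ class. It remains to compute $\Ext^1$ in internal degree $2m+1$.

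Extensions in this degree are concentrated in odd degrees, so $Sq^1$ acts on them trivially. Halving degrees identifies them with the corresponding extensions for $\mathbb{RP}^\infty_{-1}$. By \cite[Theorem 1.1]{Li}, $\Ext^1$ for $\mathbb{RP}^\infty_+$ has basis $\hat h_ah_b$, with $a,b\ge0$ and $b\ne a-1$. Here $\hat h_a$ is the class of the cell of dimension $2^a-1$, and $\hat h_ah_{a-1}=0$. The connecting map to $\Ext_A(\F_2,\F_2)$ sends $\hat h_a$ to $h_a$. In particular it is onto $\Ext^1$, so the bottom cell of $\mathbb{RP}^\infty_{-1}$ contributes nothing. The group $\Ext^2_A(\F_2,\F_2)$ has basis $h_ah_b$ with $a\le b$ and $b\ne a+1$. It follows that $\Ext^1$ for $\mathbb{RP}^\infty_{-1}$ is the span of the classes $\hat h_ah_b+\hat h_bh_a$ with $a<b$.

So our group vanishes unless $2m+2=2^i+2^j$ with $i<j$, and it has order two in that case. As $m$ is odd, $i\ge2$. The coaction on $e_{2^i-1}$ is $1\otimes e_{2^i-1}+\xi^{2^i}\otimes e_{-1}$, from which one checks that $p_{ij}$ is primitive. Its first two terms show that it represents the generator.
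\end{proof}

\begin{proof}[Proof of Theorem \ref{t:K}]
The group $\pi_{2m}D$ is finite, so it surjects onto the kernel of $\TC_{2m}(\Sp)\to\pi_{2m}\Sp$. By \eqref{e:KTC}, it suffices to show that $\pi_{2m}D\to\TC_{2m}(R)$ is zero.

Let $I$ be the fiber of $\Sp\to H\Z$. The unit of $\TC(H)$ factors through a ring map $H\Z\to\TC(H)$. Hence the composite $I\to\Sp\to\TC(R)$ lifts to a map $I\to X$. Given $a\in\pi_{2m}D$, choose a lift $\tilde a\in\pi_{2m}(D\wedge I)$ as in Lemma \ref{l:ext}. The image of $a$ in $\TC(R)$ is the image of $\tilde a$ under
\[
D\wedge I\longrightarrow D\wedge X\xrightarrow{\text{ action }}X\longrightarrow\TC(R).
\]
By Lemma \ref{l:wt2}, it is enough to prove that $\tilde a$ maps to zero in $\pi_{2m}(D\wedge X_1)$. This can be checked in mod $2$ homology, because $X_1$ is an $H$-module. We may assume that the Hurewicz image of $\tilde a$ is $p_{ij}$.

Let $\beta\colon H\Z\to\TC(H)\to\THH(H)$ be the composite ring map. By Lemma \ref{l:wt1}, the map $H\Z/\Sp=\Sigma I\to\Sigma X_1$ is given on homology by $\pa_*\beta_*$. We have $H_*\THH(H)=A_*[\mu]$, and $\pa_*$ is $A_*$-linear. For degree reasons $\beta_*\xi^2=b\xi^2+c\mu$ with $b,c\in\F_2$. The binomial theorem gives
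\[
\pa_*\beta_*\xi^{2l}=\lambda\binom lk\,c^k\,(b\xi^2+c\mu)^{l-k}.
\]
The exponents that occur in $p_{ij}$ are $l=2^{i-1}$, $l=2^{j-1}$ and $l=2k$. The positive integer $k=2^{i-2}+2^{j-2}$ is not a power of two, so $\binom lk$ is even in the first two cases. It is even in the third as well. Thus $p_{ij}$ maps to zero.
\end{proof}

\section{Further observations}

\subsection{Re-parameterizations}
We use the method of \cite{EKS,DE}, which turns an isotopy of maps into a single Lagrangian in one dimension higher.

\begin{proof}[Proof of Theorem \ref{t:param}]
An isotopy of $S^n$ lifts to a Hamiltonian isotopy of $T^*S^n$, which gives one implication. For the other, note that $\phi$ is homotopic to the identity and so preserves orientation. Choose a Hamiltonian isotopy from $z$ to $z\circ\phi$ whose Hamiltonian vanishes for times near $0$ and $1$. Its Lagrangian suspension is an embedded cylinder in $T^*(S^n\times[0,1])$ that agrees with the zero-section near both ends. Capping it with two disks gives a Lagrangian embedding of $D^{n+1}\cup_\phi D^{n+1}$ in $T^*S^{n+1}$. This sphere is standard by Theorem \ref{t:main}. By Cerf's theorem \cite{Ce}, $\phi$ is isotopic to the identity.
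\end{proof}

\subsection{The Hatcher--Waldhausen map}
Let $\mathcal H$ be the fiber of $\PP_1\to BG$, which is the stable $h$-cobordism space of a point \cite{Wa}. The lift in (W2) induces the Hatcher--Waldhausen map $G/O\to\mathcal H$. It is a rational equivalence by a theorem of B\"okstedt, and Rognes proved that it is $8$-connected at the prime $2$; see \cite{Ro}.

\begin{Corollary}
The Hatcher--Waldhausen map is injective on all $2$-local homotopy groups.
\end{Corollary}

\begin{proof}
By \cite{Ro} we may work in degree $n-1\ge4$. An element of the kernel is torsion, and so is the boundary of some $x\in\pi_nBG$. As it dies in $\mathcal H$, the class $x$ lifts to $\PP_1$. By (W1) and Theorem \ref{t:units}, the $2$-primary component of $x$ comes from $BO$, and so has trivial boundary.
\end{proof}

\end{document}
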